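\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\dbar}{\bar\partial}
\newcommand{\om}{\omega}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\bP}{\mathbf P}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Long-time limits of the pluriclosed flow]{Long-time limits of the
pluriclosed flow and inner symmetries in generalized geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the behaviour at infinite time of the pluriclosed flow, for
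arbitrary initial data, on minimal non-K\"ahler properly elliptic surfaces,
Inoue surfaces and Oeljeklaus--Toma manifolds. This confirms the
corresponding cases of the conjectural picture of Streets and Streets--Wang.
The proof rests on a comparison theorem for solutions in the same Aeppli
class, valid on any compact complex manifold. We obtain it from the
linearized flow, which we also relate to the inner symmetries of a Courant algebroid.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The pluriclosed flow of Streets and Tian \cite{ST1} extends the
K\"ahler--Ricci flow to hermitian metrics with $\partial\dbar\om=0$. Every
compact complex surface carries such metrics, and Streets \cite{Sgeom} has
proposed to geometrize complex surfaces by means of the flow. For two
families of non-K\"ahler surfaces the solution is conjectured to expand in
some directions only, so that $\om(t)/t$ collapses. A minimal properly
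elliptic surface should converge to its base, with the hyperbolic metric,
and an Inoue surface should converge to a circle. In both cases an expanding
soliton should appear on the universal cover. The same picture, with a flat
torus in place of the circle, is conjectured on Oeljeklaus--Toma manifolds,
the analogues of Inoue surfaces in higher dimensions \cite{SW}.

These predictions have been verified for symmetric initial data: by Boling
\cite{Bol} and Fusi--Vezzoni \cite{FV} for locally homogeneous metrics, and
by Streets \cite{SRYM} for torus-invariant metrics on elliptic fibrations.
For arbitrary data, long-time existence was proved by Garcia-Fernandez,
Jordan and Streets \cite{GJS} on elliptic surfaces and by Streets and Wang
\cite{SW} on Oeljeklaus--Toma manifolds. Fusi, Stanfield and Vezzoni
\cite{FSV} have recently unified and extended both results. Convergence has,
to our knowledge, remained open. In \cite{GJS} it is stated as an
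expectation, and in \cite{SW} it is deduced from conjectural a priori bounds.

In this paper we prove convergence for all initial data. Our argument has
a parallel in work of Garcia-Fernandez, Rubio and Tipler \cite{GRT}. In their study
of the Strominger system, the variations that preserve the flux class are
treated as variations of a generalized metric on a fixed Courant algebroid,
and are compared with the \emph{inner symmetries} of that algebroid. Here we
have a parabolic problem. A variation of a pluriclosed metric within its
Aeppli class is generated by a section of the algebroid. Along the flow, the
squared norm of this section turns out to be a subsolution of the heat
equation, and the defect is the squared norm of its action as an inner
symmetry. It follows that solutions in one Aeppli class cannot drift apart,
so that it is enough to understand one of them.

\subsection*{Background}

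Let $X$ be a compact connected complex manifold of dimension $n$. The
pluriclosed flow is
\begin{equation}\label{eq:PCF}
\partial_t\om=-\rho_B^{1,1}(\om),\qquad \partial\dbar\om=0,
\end{equation}
where $\rho_B$ is the Ricci form of the Bismut connection. For a
$(1,0)$-form $\alpha$ we set
$$
D\alpha=i(\partial\bar\alpha-\dbar\alpha).
$$
The \emph{Aeppli class} of $\om$ is the affine space $\om+\im D$. We call a
class \emph{immortal} if every metric in it is the initial value of a
solution of \eqref{eq:PCF} on $[0,\infty)$.

Let $\nabla$, $R$ and $T$ be the Chern connection, its curvature and its
torsion. We measure curvature by
$$
\kappa=\big(|R|^2+|\nabla T|^2+|T|^4\big)^{1/2}.
$$
A solution on $[0,\infty)$ is of \emph{Type III} if $\kappa\le C/t$.

The manifolds of our interest have universal cover $\HH^q\times\CC^q$, where
$\HH$ is the upper half-plane and $q=1$ for surfaces. With coordinates
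$(w_j,z_j)$, we write
$$
y_j=\Im w_j,\qquad e_j=dw_j/y_j,\qquad \om_{\HH}=i\sum_j e_j\wedge\bar e_j .
$$
To each family we attach two semipositive forms.
$$
\begin{array}{l|c|c}
X&\om_\infty&\om_F\\ \hline
\text{properly elliptic}&\frac12\om_\HH& i\,dz\wedge d\bar z\\[2pt]
\text{Inoue of type }S^\pm&\om_\HH&
 i\,(dz-(\Im z) e)\wedge(d\bar z-(\Im z)\bar e)\\[2pt]
\text{Oeljeklaus--Toma, Inoue of type }S_M&\frac34\om_\HH&
 i\sum_j y_j\,dz_j\wedge d\bar z_j
\end{array}
$$
The form $\om_\infty$ descends to $X$. The family $t\om_\infty+\om_F$ solves
\eqref{eq:PCF} on the universal cover. It is an expanding soliton, since it
is $t$ times the pull-back of $\om_\infty+\om_F$ by $z\mapsto z/\sqrt t$.

\subsection*{Main results}

\begin{theorem}\label{th:main}
Let $X$ be a minimal non-K\"ahler properly elliptic surface, an Inoue
surface or an Oeljeklaus--Toma manifold. Let $\om(t)$, $t\in[0,\infty)$, be
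the solution of \eqref{eq:PCF} starting at an arbitrary pluriclosed metric.
\begin{enumerate}
\item The solution is of Type III.
\item For $t\ge1$ we have $|\om(t)/t-\om_\infty|_{\om(0)}\le Ct^{-1/2}$.
\item $(X,\om(t)/t)$ converges in the Gromov--Hausdorff sense to,
respectively, the hyperbolic base orbifold, a circle or a flat torus of
dimension $q$. The limit depends only on $X$.
\item There are diagonal linear automorphisms $\Phi_\lambda$ of $\CC^q$ such
that, as $\lambda\to\infty$,
$$
\lambda^{-1}\Phi_\lambda^*\om(\lambda t)\longrightarrow t\om_\infty+\om_F
$$
smoothly on compact subsets of $\HH^q\times\CC^q\times(0,\infty)$.
\end{enumerate}
\end{theorem}

The analytic part of the proof makes no use of the geometry of these
manifolds. Define the \emph{curvature scale} of a solution by
\begin{equation}\label{eq:ell}
\ell(t)=\min\Big\{\sqrt t,\ \inf_{x\in X,\ 0\le t'\le t}
\big(\kappa(x,t')^{-1/2}+\sqrt{t-t'}\big)\Big\}.
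\end{equation}

\begin{theorem}\label{th:comparison}
There are constants $c=c(n)$ and $C_m=C_m(n)$ with the following property.
Let $\om_0(0)$ and $\om_1(0)=\om_0(0)+D\alpha$ be pluriclosed metrics on
$X$, and suppose that $|\alpha|\le L$ with respect to both. Assume that the
solutions of \eqref{eq:PCF} starting on the segment between them exist on
$[0,t]$, where $t>0$. Then
\begin{equation}\label{eq:lip}
|\ell_1(t)-\ell_0(t)|\le cL .
\end{equation}
If $\ell_0(t)\ge 2cL$, then at time $t$ we have $\frac12g_0\le g_1\le2g_0$
and
\begin{equation}\label{eq:close}
|\nabla^m(g_1-g_0)|\le C_m\,L\,\ell_0(t)^{-m-1},\qquad m\ge0,
\end{equation}
where the norm and the connection are those of $g_0(t)$.
\end{theorem}

The point is that $L$ is read off at time zero. In an immortal class, if the
curvature of one solution tends to zero, then all the other solutions are
asymptotic to it. We prove Theorem \ref{th:comparison} in Sections
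\ref{sec:linear} and \ref{sec:comparison}. Theorem \ref{th:main} is then
reduced to finding one explicit solution in each Aeppli class. We do this
first for elliptic surfaces, in Section \ref{sec:elliptic}, and then for the
remaining manifolds, in Section \ref{sec:solvable}.

Section \ref{sec:further} gives two further applications. Streets \cite{S26}
has recently proved the maximal existence conjecture of \cite{ST3} on
K\"ahler manifolds, and convergence when $c_1<0$ or $c_1=0$. With his
existence theorem as input, we identify the weak limit whenever the
canonical bundle is nef.

\begin{theorem}\label{th:kahler}
Let $X$ be K\"ahler with $K_X$ nef, and let $\om(t)$ solve \eqref{eq:PCF}.
Let $\hat\om(t)$ be a K\"ahler--Ricci flow starting in the Aeppli class of
$\om(0)$. Then $(\om(t)-\hat\om(t))/t\to0$ as currents, and $\om(t)$ is of
Type III if and only if $\hat\om(t)$ is. In particular, if $X$ is
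projective, $K_X$ is semiample and the Kodaira dimension is strictly between
$0$ and $n$, then $\om(t)/t$ converges as a current to the pull-back of the
Song--Tian metric on the canonical model.
\end{theorem}

A pluriclosed metric with $\rho_B=0$ is called \emph{Bismut
Hermitian--Einstein}. It is asked in \cite{GJS} whether the flow converges
when such a metric exists. Within the Aeppli class of that metric, we show
that only a finite-time singularity could prevent this.

\begin{theorem}\label{th:BHE}
Suppose that the Aeppli class of a Bismut Hermitian--Einstein metric $\om_*$
is immortal. Then every solution of \eqref{eq:PCF} in this class converges
smoothly to $\psi^*\om_*$, for some $\psi\in\Aut_0(X)$. In particular,
$\om_*$ is the only Bismut Hermitian--Einstein metric in its class up to
$\Aut_0(X)$.
\end{theorem}

The hypothesis of Theorem \ref{th:BHE} is predicted by the maximal existence
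conjecture, which we do not prove. Theorems \ref{th:main} and
\ref{th:kahler} are unconditional.

Some ingredients of the proof have precedents. A linear equation of the
shape \eqref{eq:linear}, with a Bochner formula like \eqref{eq:bochner}, is
used in \cite{SBI,AFSU,S26} to control the $1$-form potential of a solution
relative to a K\"ahler background. What we add is that \eqref{eq:linear} is
the linearization of the flow at \emph{any} solution, so that no K\"ahler
background is needed. For K\"ahler variations of a K\"ahler--Ricci flow, the
resulting bound is the familiar gradient estimate for the heat equation
along a Ricci flow. The local stability of steady pluriclosed solitons has
been studied by Lee \cite{Lee}.

\section{Inner symmetries and the linearized flow}\label{sec:linear}

In this section we describe how a variation of the initial metric within its
Aeppli class propagates along the flow.

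\subsection{Notation}

We write $\om=ig_{j\bar k}dz^j\wedge d\bar z^k$, and identify real
$(1,1)$-forms with hermitian tensors in the same way. Thus
$$
(D\alpha)_{j\bar k}=\partial_{\bar k}\alpha_j+\partial_j\bar\alpha_{\bar k}.
$$
For a real function $u$ we have $D(\partial u)=2i\partial\dbar u$ and
$D(i\partial u)=0$. The image of $D$ consists of the real $(1,1)$-forms in
$\im\partial+\im\dbar$. We call the forms in $\im\partial+\im\dbar$
\emph{Aeppli-exact}. They form a closed subspace in the $C^\infty$ topology,
because Aeppli cohomology is finite dimensional.

The Chern connection splits by type as $\nabla=\nabla'+\nabla''$. We use
\begin{gather*}
\Gamma^p_{jk}=g^{p\bar q}\partial_jg_{k\bar q},\qquad
T_{jk\bar l}=\partial_jg_{k\bar l}-\partial_kg_{j\bar l},\qquad
\tau_j=g^{k\bar l}T_{jk\bar l},\\
S_{j\bar k}=g^{p\bar q}R_{p\bar qj\bar k},\qquad
Q_{j\bar k}=g^{p\bar q}g^{r\bar l}T_{jp\bar l}\overline{T_{kq\bar r}},\\
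\Delta=g^{p\bar q}\nabla_p\nabla_{\bar q},\qquad \square=\partial_t-\Delta .
\end{gather*}
On a surface, $\tau$ is characterized by $\partial\om=\tau\wedge\om$. For
pluriclosed metrics, \eqref{eq:PCF} has the two equivalent forms \cite{ST1}
\begin{align}
\partial_t\om&=i\partial\dbar\log\det g-D\tau,\label{eq:PCF1}\\
\partial_tg&=-S+Q.\label{eq:PCF2}
\end{align}
The second one is strictly parabolic on the space of all hermitian metrics
\cite{ST2}. In particular, solutions depend smoothly on their initial data.

\subsection{Relation with generalized geometry}

A pluriclosed metric determines a closed $3$-form $H=d^c\om$, where
$d^c=i(\dbar-\partial)$. Hence it determines an exact Courant algebroid
$E=TX\oplus T^*X$, with the generalized metric $V_\pm=\{Y\pm g(Y)\}$. As in
\cite[Sec.~5]{GRT}, the mixed brackets $[b_-,a_+]_+$ and $[a_+,b_-]_-$ of
sections of $V_\pm$ are given by the connections
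$$
\nabla^\pm=\nabla^g\pm\tfrac12g^{-1}H .
$$
Here $\nabla^-$ is the Bismut connection, which preserves the complex
structure $J$.

A variation $\dot\om=D\alpha$ satisfies
$$
\dot H=db,\qquad b=\partial\alpha+\dbar\bar\alpha .
$$
This is the linearized anomaly equation of \cite[Sec.~4]{GRT} with trivial
gauge group, so $D\alpha$ is a variation of the generalized metric on the
fixed algebroid $E$. The potential $\alpha$ also defines a section of $E$,
namely
$$
a_+=g^{-1}A+A\in\Omega^0(V_+),\qquad A=i(\bar\alpha-\alpha).
$$
The inner symmetry $[a_+,\cdot]$ moves the generalized metric by the tensor
$b_-\mapsto[a_+,b_-]_+$, that is, by $-\nabla^+A$. To compare the two
variations, set
\begin{equation}\label{eq:P}
\xi^j=g^{j\bar k}\bar\alpha_{\bar k},\qquad
B_{p\bar r}=\xi^jT_{jp\bar r},\qquad
\bP\alpha=(\nabla'\alpha,\ \nabla''\alpha-B),
\end{equation}
where $(\nabla''\alpha)_{p\bar r}=\partial_{\bar r}\alpha_p$.

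\begin{lemma}\label{lem:inner}
The components of $\nabla^+A$ are $-i\,\bP\alpha$ and its conjugate. If
$Y=\xi+\bar\xi$, then the tensors $\mathcal L_YJ$ and
$\mathcal L_Yg-2D\alpha$ are pointwise linear functions of $\bP\alpha$.
\end{lemma}

\begin{proof}
The Bismut connection is given by
$\nabla^-_{\partial_j}\partial_k=\Gamma^p_{kj}\partial_p$ and
$\nabla^-_{\partial_p}\partial_{\bar r}
=g^{l\bar k}T_{pl\bar r}\partial_{\bar k}$. From
$\nabla^+_UW=\nabla^-_WU+[U,W]$ we get
$$
\nabla^+_jA_k=-i\nabla_j\alpha_k,\qquad
\nabla^+_{\bar r}A_p=-i\partial_{\bar r}\alpha_p-i\xi^lT_{pl\bar r}
=-i(\nabla''\alpha-B)_{p\bar r}.
$$
The tensor $\mathcal L_YJ$ and the $(2,0)+(0,2)$ part of $\mathcal L_Yg$ are
linear in $\dbar\xi$, which is the conjugate of $\nabla'\alpha$ with an
index raised. Finally,
$$
\xi^j\partial_jg_{p\bar r}+g_{j\bar r}\partial_p\xi^j
=\partial_p\bar\alpha_{\bar r}+B_{p\bar r}.
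$$
Adding the hermitian adjoint gives $(\mathcal L_Yg)^{1,1}=D\alpha+B+B^*$.
This equals $2D\alpha-(\nabla''\alpha-B)-(\nabla''\alpha-B)^*$.
\end{proof}

\subsection{Linearization and the maximum principle}

Along a solution of \eqref{eq:PCF}, consider the real-linear, strictly
parabolic system
\begin{equation}\label{eq:linear}
\partial_t\alpha_j=\Delta\alpha_j
+g^{p\bar q}T^r_{jp}\nabla_r\bar\alpha_{\bar q},
\end{equation}
where $T^r_{jp}=\Gamma^r_{jp}-\Gamma^r_{pj}$.

\begin{lemma}\label{lem:linear}
If $\alpha$ solves \eqref{eq:linear}, then $D\alpha$ solves the
linearization of \eqref{eq:PCF2}.
\end{lemma}

\begin{proof}
The right-hand sides of \eqref{eq:PCF1} and \eqref{eq:PCF2} agree on
pluriclosed metrics, so their derivatives agree in the pluriclosed direction
$h=D\alpha$. Locally, the right-hand side of \eqref{eq:PCF1} is $Dv$, with
$v=\frac12\partial\log\det g-\tau$. From
$\dot\Gamma^p_{jk}=g^{p\bar q}\nabla_jh_{k\bar q}$ and $\tau_j=T^p_{jp}$ we
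obtain
$$
\dot v_j=g^{p\bar q}\nabla_ph_{j\bar q}-\tfrac12\partial_j\tr_gh .
$$
Put $f=g^{p\bar q}\nabla_{\bar q}\alpha_p$, so that $\tr_gh=f+\bar f$. The
Chern curvature has no $(2,0)$ part, and hence
$$
\nabla_p\nabla_j\bar\alpha_{\bar q}
=\nabla_j\nabla_p\bar\alpha_{\bar q}+T^r_{jp}\nabla_r\bar\alpha_{\bar q}.
$$
Therefore
$$
\dot v_j=\Delta\alpha_j+g^{p\bar q}T^r_{jp}\nabla_r\bar\alpha_{\bar q}
+\tfrac12\partial_j(\bar f-f).
$$
The last term is $-i\partial_j\Im f$, which lies in the kernel of $D$. Thus
$D\dot v=\partial_tD\alpha$.
\end{proof}

\begin{lemma}\label{lem:bochner}
Any local solution of \eqref{eq:linear} satisfies
\begin{equation}\label{eq:bochner}
\square|\alpha|^2=-|\bP\alpha|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Commuting derivatives once gives
$$
\Delta|\alpha|^2=2\Re\langle\Delta\alpha,\alpha\rangle+S(\xi,\bar\xi)
+|\nabla'\alpha|^2+|\nabla''\alpha|^2 .
$$
By \eqref{eq:PCF2} and \eqref{eq:linear},
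$$
\partial_t|\alpha|^2=(S-Q)(\xi,\bar\xi)
+2\Re\langle\Delta\alpha,\alpha\rangle+2\Re\langle B,\nabla''\alpha\rangle .
$$
Since $Q(\xi,\bar\xi)=|B|^2$, subtracting the first identity from the second
gives $-|\nabla'\alpha|^2-|\nabla''\alpha-B|^2$.
\end{proof}

\begin{proposition}\label{prop:contraction}
In the setting of Theorem \ref{th:comparison}, let $\om_s$, $s\in[0,1]$, be
the solution starting at $\om_0(0)+sD\alpha$. Let $\alpha_s$ solve
\eqref{eq:linear} along $\om_s$, with initial value $\alpha$. Then, on
$X\times[0,t]$,
$$
\partial_s\om_s=D\alpha_s,\qquad |\alpha_s|_{g_s}\le L .
$$
\end{proposition}

\begin{proof}
By Lemma \ref{lem:linear}, $\partial_s\om_s$ and $D\alpha_s$ solve the same
linear strictly parabolic system with the same initial value, so they are
equal. The function $g\mapsto|\alpha|^2_g$ is convex, and so the bound holds
at time zero. It is preserved by \eqref{eq:bochner} and the maximum
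principle.
\end{proof}

\section{Comparison of solutions}\label{sec:comparison}

Proposition \ref{prop:contraction} bounds a potential for the variation of
the metric. Bounding the variation itself requires curvature bounds for all
the intermediate solutions, which are not known in advance. We obtain both
together by differentiating the curvature scale in $s$. Until the end of the
proof of Theorem \ref{th:comparison}, constants depend only on $n$ and on
the number of derivatives.

\subsection{The curvature scale}

From \eqref{eq:ell} and the subadditivity of the square root, we have
\begin{equation}\label{eq:triangle}
\ell(t)\le\ell(t')+\sqrt{t-t'}\quad\text{for }t'\le t,\qquad
\ell(t)\le\kappa(x,t)^{-1/2}.
\end{equation}
Furthermore, $\kappa\le r^{-2}$ on $X\times[t-r^2,t]$ for $r=\ell(t)/2$.

\begin{lemma}\label{lem:bernstein}
If $\alpha$ solves \eqref{eq:linear} and $|\alpha|\le L$ on $X\times[0,t]$,
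then $|\nabla^m\alpha|\le C_mL\,\ell(t)^{-m}$ at time $t$.
\end{lemma}

\begin{proof}
After a parabolic rescaling and a shift of time, we can assume that
$\kappa\le1$ on $X\times[-\frac12,\frac12]$, and we need a bound at time
$\frac12$. The derivative estimates of \cite[Sec.~7]{ST2} state that bounds
on $R$, $\nabla T$ and $T$ over a time interval give bounds on all their
covariant derivatives away from the initial time. Thus $\nabla^jR$ and
$\nabla^jT$ are bounded on $[0,\frac12]$, for all $j$.

Commuting derivatives in \eqref{eq:linear}, we find that
$\square\nabla^m\alpha$ is a linear combination, with bounded coefficients,
of the tensors $\nabla^j\alpha$, $j\le m+1$, and their conjugates. Hence
$$
\square|\nabla^m\alpha|^2\le-\tfrac12|\nabla^{m+1}\alpha|^2
+C_m\sum_{j\le m}|\nabla^j\alpha|^2 .
$$
For suitable constants $1=\epsilon_0\gg\epsilon_1\gg\dots\gg\epsilon_m>0$,
the function $F=\sum_{j\le m}\epsilon_jt^j|\nabla^j\alpha|^2$ then satisfies
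$\square F\le CL^2$ on $[0,\frac12]$. As $F\le L^2$ at time zero, the
maximum principle gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:comparison}]
We use the family of Proposition \ref{prop:contraction} and write
$h=\partial_sg_s$. By Lemma \ref{lem:bernstein}, at any time $t'\in(0,t]$,
\begin{equation}\label{eq:h}
|\nabla^mh|_{g_s}\le C_mL\,\ell_s(t')^{-m-1}.
\end{equation}
The variation of the Chern connection is $g^{-1}\nabla'h$. It follows that,
wherever $\kappa_s>0$,
\begin{equation}\label{eq:dkappa}
|\partial_s\kappa_s|\le
C\big(\kappa_s|h|+\kappa_s^{1/2}|\nabla h|+|\nabla^2h|\big).
\end{equation}

Replacing $\kappa$ by $\max\{\kappa,1/t\}$ does not change \eqref{eq:ell}.
Hence $s\mapsto\ell_s(t)$ is a Lipschitz function, and it suffices to bound
its derivative at a point $s\in(0,1)$ where the derivative exists. If
$\ell_s(t)=\sqrt t$, then $s$ is a maximum point and the derivative is zero.
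Otherwise there is a point $(x,t')$ such that
\begin{equation}\label{eq:active}
\ell_s(t)=\kappa_s(x,t')^{-1/2}+\sqrt{t-t'} .
\end{equation}
For nearby values of $s$, the right-hand side is an upper bound for the
left-hand side, so the two have the same derivative. Comparing
\eqref{eq:active} with the two inequalities in \eqref{eq:triangle} gives
$$
\ell_s(t')=\kappa_s(x,t')^{-1/2}.
$$
In particular $t'>0$. By \eqref{eq:h} and \eqref{eq:dkappa}, we have
$|\partial_s\kappa_s|\le CL\kappa_s^{3/2}$ at $(x,t')$. Therefore
$$
|\partial_s\ell_s(t)|=\tfrac12\kappa_s^{-3/2}|\partial_s\kappa_s|\le cL,
$$
which proves \eqref{eq:lip}.

Assume now that $\ell_0(t)\ge2cL$, and rescale so that $\ell_0(t)=1$. Note
that $L$ scales like a length. Then $L\le1/2c$ and $\ell_s(t)\ge\frac12$ for
all $s$, so \eqref{eq:h} gives $|\nabla^mh|_{g_s}\le C_mL$ at time $t$.
Enlarging $c$ if necessary, the case $m=0$ integrates to
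$\frac12g_0\le g_s\le2g_0$ and $|g_s-g_0|\le C_0L$.

For higher derivatives, let $\nabla^s$ be the Chern connection of $g_s(t)$.
The difference $\nabla^s-\nabla^0$ is a component of $g_s^{-1}\nabla^0g_s$.
Thus $(\nabla^0)^mh$ is a linear combination of the $(\nabla^s)^jh$,
$j\le m$, whose coefficients are polynomials in $g_s^{-1}$ and
$(\nabla^0)^kg_s$, $k\le m$, of degree at most one in $(\nabla^0)^mg_s$. By
induction on $m$ we get
$$
|\partial_s(\nabla^0)^mg_s|\le C_mL\big(1+|(\nabla^0)^mg_s|\big),
$$
and \eqref{eq:close} follows from Gronwall's inequality.
\end{proof}

\subsection{Reduction to model solutions}

By \eqref{eq:ell}, a solution on $[0,\infty)$ is of Type III if and only if
$\ell(t)\ge\epsilon\sqrt t$ for some $\epsilon>0$ and all large $t$. Theorem
\ref{th:comparison} has therefore the following consequence.

\begin{corollary}\label{cor:III}
Let $\om(t)$ and $\hat\om(t)$ start in the same immortal Aeppli class. If
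$\hat\om(t)$ is of Type III, then so is $\om(t)$, and
\begin{equation}\label{eq:III}
|\hat\nabla^m(g-\hat g)|_{\hat g}\le C_m\,t^{-(m+1)/2},\qquad t\ge1 .
\end{equation}
\end{corollary}

Let $X$ be as in Theorem \ref{th:main}. Measuring lengths of curves with the
semipositive form $\om_\infty$ defines a continuous pseudo-distance
$d_\infty$ on $X$. We denote by $X_\infty$ the associated metric space. By a
\emph{model solution} we mean a Type III solution $\hat\om(t)$ which
satisfies conclusions (2) and (4) of Theorem \ref{th:main}, and such that
$\hat\om(t)/t\ge(1-o(1))\om_\infty$.

\begin{proposition}\label{prop:reduction}
If an immortal Aeppli class contains the initial value of a model solution,
then every solution starting in this class satisfies conclusions (1), (2)
and (4) of Theorem \ref{th:main}. Moreover, $(X,\om(t)/t)$ converges to
$X_\infty$ in the Gromov--Hausdorff sense.
\end{proposition}

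\begin{proof}
Corollary \ref{cor:III} gives (1), and also
$\pm(\om-\hat\om)\le Ct^{-1/2}\hat\om$. Since $\hat\om(t)\le Ct\,\om(0)$ for
$t\ge1$, this implies (2). It also gives $\om(t)/t\ge(1-o(1))\om_\infty$.

After the rescaling in (4), the right-hand side of \eqref{eq:III} becomes
$C_m\lambda^{-1/2}t^{-(m+1)/2}$. Hence the rescalings of $\om$ and $\hat\om$
have the same limit, with all space derivatives. Time derivatives converge
by \eqref{eq:PCF2}.

Let $d_t$ be the distance of $\om(t)/t$. The lower bound gives
$d_t\ge(1-o(1))d_\infty$. Applying (2) along a fixed curve gives
$\limsup d_t\le d_\infty$ pointwise. The functions $d_t$ are equicontinuous
by (2), so $d_t\to d_\infty$ uniformly on $X\times X$.
\end{proof}

\section{Long-time limits: elliptic case}\label{sec:elliptic}

We now carry out this reduction in the simplest case, where a compact torus
of automorphisms is available. The following identity will also be used in
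the next section.

\begin{lemma}\label{lem:cartan}
If $Z$ is a holomorphic vector field and $\partial\dbar\eta=0$, then
$$
\mathcal L_{\bar Z}\mathcal L_Z\eta
=\partial(\mathcal L_{\bar Z}\iota_Z\eta)
+\dbar(\iota_{\bar Z}\iota_Z\partial\eta).
$$
\end{lemma}

\begin{proof}
Since $\iota_Z$ anticommutes with $\dbar$, we have
$\mathcal L_Z\eta=\partial\iota_Z\eta+\iota_Z\partial\eta$, and the last
term is $\dbar$-closed. Now apply
$\mathcal L_{\bar Z}=\dbar\iota_{\bar Z}+\iota_{\bar Z}\dbar$, which
commutes with $\partial$.
\end{proof}

Let $X$ be a minimal non-K\"ahler properly elliptic surface. It has a finite
unramified Galois cover which is a principal elliptic bundle
$\pi\colon X'\to\Sigma$ over a curve of genus at least two (see
\cite{TWY,GJS}). The deck group $\Gamma$ permutes the fibres, and
$\Sigma/\Gamma$ is the base orbifold of $X$. By \cite{GJS}, the flow exists
for all time on any minimal non-K\"ahler surface of non-negative Kodaira
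dimension. So every Aeppli class on $X'$ is immortal.

Let $Z=\partial/\partial z$ generate the principal action. We regard
$\om_\HH=ie\wedge\bar e$ as a form on $\Sigma$, and omit $\pi^*$ from the
notation.

\begin{lemma}\label{lem:ellipticclass}
The Aeppli class of any pluriclosed metric $\om$ on $X'$ contains a metric
\begin{equation}\label{eq:ellipticmodel}
\hat\om=a\,\om_\HH+b\,i\phi\wedge\bar\phi .
\end{equation}
Here $a,b>0$ are constants, and $\phi$ is an invariant $(1,0)$-form with
$\phi(Z)=1$ and $d\phi=k\,e\wedge\bar e$ for a constant $k\ne0$.
\end{lemma}

\begin{proof}
Expand $\om$ in a Fourier series for the principal action. Each term is
$\partial\dbar$-closed. On a non-invariant term
$\mathcal L_{\bar Z}\mathcal L_Z$ acts by a non-zero scalar, so that term is
Aeppli-exact by Lemma \ref{lem:cartan}. We can therefore replace $\om$ by
its average. This has the form $b\,i\phi'\wedge\bar\phi'+\eta$, with $\phi'$
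an invariant $(1,0)$-form, $\phi'(Z)=1$, and $b>0$ and $\eta$ defined on
$\Sigma$. Contracting $\partial\dbar\om=0$ with $Z$ and $\bar Z$ gives
$\partial\dbar b=0$, so $b$ is constant.

The form $d\phi'$ comes from $\Sigma$. Solving a Poisson equation, we find
$u\colon\Sigma\to\CC$ such that $\phi=\phi'+\partial u$ satisfies
$d\phi=k\,e\wedge\bar e$ with $k$ constant. If $k$ were zero, then
\eqref{eq:ellipticmodel} would be a K\"ahler metric on $X'$, and $X$ would
be K\"ahler. Thus $k\ne0$, and
\begin{equation}\label{eq:Dphi}
D(\bar k\phi)=-2|k|^2\om_\HH .
\end{equation}
Any $(1,1)$-form on $\Sigma$ is a multiple of $\om_\HH$ plus a
$\partial\dbar$-exact form, so it is Aeppli-exact on $X'$. So is
$\partial u\wedge\bar\phi=\partial(u\bar\phi)-u\,\partial\bar\phi$. Hence
$\om$ lies in the class of \eqref{eq:ellipticmodel}, for any $a>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} for elliptic surfaces]
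For the metric \eqref{eq:ellipticmodel} we have $\det g=ab/y^2$ and
$\partial\om=ib\bar k\,\phi\wedge e\wedge\bar e$, so
$\tau=(b\bar k/a)\phi$. Using $i\partial\dbar\log y=-\frac14\om_\HH$ and
\eqref{eq:Dphi}, equation \eqref{eq:PCF1} reduces to
$$
\dot a=\frac12+\frac{2b|k|^2}{a},
$$
with $b$ and $\phi$ fixed. Hence $a=t/2+O(\log t)$.

The local unitary coframe $(\sqrt a\,e,\sqrt b\,\phi)$ has structure
functions which are constant in space and of size $O(t^{-1/2})$. The same is
then true of the coefficients of the Chern connection, so $\kappa=O(1/t)$.
On the universal cover, $\phi-dz$ is a form on $\HH$, and (4) holds with
$\Phi_\lambda(z)=\sqrt{\lambda/b}\,z$. Thus $\hat\om(t)$ is a model
solution.

Proposition \ref{prop:reduction} now applies on $X'$, where $d_\infty$ is
the pull-back of the distance of $(\Sigma,\frac12\om_\HH)$. A solution on
$X$ lifts to a $\Gamma$-invariant solution on $X'$. The estimates and the
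uniform convergence of distances pass to the quotient, with limit
$\Sigma/\Gamma$.
\end{proof}

\section{Long-time limits: Inoue surfaces and Oeljeklaus--Toma manifolds}
\label{sec:solvable}

The remaining manifolds have no torus of automorphisms over which we could
average the metric. After recalling their construction, we identify their
Aeppli classes and find a model solution in each.

\subsection{Notation and long-time existence}

Let $K$ be a number field with $q\ge1$ real embeddings
$\sigma_1,\dots,\sigma_q$ and $q'\ge1$ pairs of complex embeddings,
represented by $\sigma_{q+1},\dots,\sigma_{q+q'}$. Let $U$ be a group of
totally positive units which is mapped isomorphically by
$(\log\sigma_1,\dots,\log\sigma_q)$ onto a lattice $\log U\subset\RR^q$. Let
$\Lambda\subset K$ be a $U$-invariant lattice. Through the embeddings,
$\Lambda$ acts on $\HH^q\times\CC^{q'}$ by translations and $U$ acts by
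multiplication. The compact quotient
$$
X=(\HH^q\times\CC^{q'})/(U\ltimes\Lambda)
$$
is an \emph{Oeljeklaus--Toma manifold} \cite{OT}. One usually takes
$\Lambda=\mathcal O_K$. We allow other lattices so as to include all Inoue
surfaces of type $S_M$, for which $q=q'=1$. By \cite{Oti,ADOS}, $X$ carries
a pluriclosed metric if and only if $q'=q$ and, after renumbering,
\begin{equation}\label{eq:units}
\sigma_j(u)\,|\sigma_{q+j}(u)|^2=1,\qquad u\in U,\quad 1\le j\le q .
\end{equation}
This does not depend on $\Lambda$, since different lattices give manifolds
with a common finite cover. We assume \eqref{eq:units} from now on. The
coframe $(e_j,\sqrt{y_j}\,dz_j)$ is then invariant under $U\ltimes\Lambda$
up to constant phases.

An Inoue surface of type $S^+$ is a quotient of $\HH\times\CC$ by a group
generated by a map $(w,z)\mapsto(\gamma w,z+\zeta)$, with $\gamma>1$ and
$\zeta\in\CC$, and by maps $(w,z)\mapsto(w+a_j,z+b_jw+c_j)$ with real
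coefficients \cite{Inoue}. The forms $e$ and
$$
\phi=dz-v\,e,\qquad v=\Im z-\nu\log y,\qquad \nu=\Im\zeta/\log\gamma,
$$
are invariant. For type $S^-$ the first generator is
$(w,z)\mapsto(\gamma w,-z)$. In that case we put $\nu=0$, and $\phi$ is
invariant up to sign.

In all cases, $\log y$ defines a fibration of $X$ over a torus of dimension
$q$, and the leaves $\{w\}\times\CC^q$ are dense in the fibres (see
\cite{TW,FV}). The pseudo-distance $d_\infty$ vanishes along the leaves, and
hence along the fibres. On the other hand, the metric tensor of $\om_\infty$
dominates a constant multiple of $\sum(d\log y_j)^2$, with equality along
curves on which $\Re w$ is constant. It follows that $X_\infty$ is the base
torus with this flat metric.

For Oeljeklaus--Toma manifolds the next lemma is due to Streets and Wang
\cite{SW}; see also \cite{FSV}. We include a proof because we need it for
all Inoue surfaces as well, and we claim no novelty for it.

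\begin{lemma}\label{lem:immortal}
On Inoue surfaces and Oeljeklaus--Toma manifolds, every Aeppli class is
immortal.
\end{lemma}

\begin{proof}
By \cite{JS,GJS}, a solution determines hermitian metrics $G(t)$, with fixed
determinant, on a holomorphic Courant algebroid. They satisfy
$$
\square\tr_GG(0)\le C\,\tr_gg(0)\,\tr_GG(0),
$$
and the solution extends past any finite time up to which $G(t)$ stays
uniformly equivalent to $G(0)$. So it suffices to bound $\tr_gg(0)$ on
finite time intervals.

A time-independent local holomorphic $1$-form $\beta$ solves
\eqref{eq:linear}. By \eqref{eq:bochner},
$\square|\beta|^2\le-|\nabla'\beta|^2$, and hence
$\square\log|\beta|^2\le0$. Since $\Delta\log y_j=-\frac14|e_j|^2$, we get
$$
\square\log|e_j|^2\le-\tfrac12|e_j|^2,\qquad
\square\log(y_j|dz_j|^2)\le\tfrac14|e_j|^2 .
$$
The first inequality bounds $|e_j|$ in all cases. The second one completes
the proof for Oeljeklaus--Toma manifolds.

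For type $S^\pm$ it remains to bound $M(t)=\max_X|\phi|^2$. On the universal
cover,
$$
2i\,\partial v=\phi+(v-\nu)e,\qquad \Delta v=\tfrac\nu4|e|^2 .
$$
Thus $P=1+v^2$ satisfies $\Delta P\le C(M+P)$, and the function
$$
W=C_0e^{Ct}\Big(P+C\int_0^tM\Big)
$$
satisfies $\square W\ge0$. For large $C_0$ we have $|dz|^2\le W$ at time
zero. On a compact time interval the cover has bounded geometry, and $v$
grows at most exponentially with the distance. So the maximum principle
applies, and gives $|dz|^2\le W$. Restricting to a compact fundamental
domain, we find $M\le C'(1+\int_0^tM)$ on finite intervals. Gronwall's
inequality bounds $M$.
\end{proof}

\subsection{Inoue surfaces of type $S^\pm$}

\begin{proof}[Proof of Theorem \ref{th:main} for type $S^\pm$]
For $p\in\RR$ put $\phi_p=\phi-p\,e$, with $p=0$ for type $S^-$. The
structure equations are
$$
de=-\frac1{2i}\,e\wedge\bar e,\qquad
d\phi_p=\frac1{2i}\,e\wedge(\phi_p-\bar\phi_p+\nu\bar e).
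$$
They give
$\partial(\phi_p\wedge\bar\phi_p)
=\frac1{2i}e\wedge\phi_p\wedge(\bar\phi_p+\nu\bar e)$, which is
$\dbar$-closed. Hence, for constants $a,b>0$, the metric
$$
\hat\om=a\,\om_\HH+b\,i\phi_p\wedge\bar\phi_p
$$
is pluriclosed, with $\det\hat g=ab/y^2$ and
$\tau=\frac1{2i}\big(e-\frac{\nu b}{a}\phi_p\big)$.

The Aeppli cohomology of an Inoue surface in bidegree $(1,1)$ has dimension
one \cite{ADT}. Integration against the closed form $\om_\HH$ is a linear
function on it, which is positive on classes of metrics. So the class of any
pluriclosed metric contains a metric $\hat\om$, with $a=b$ and $p=0$.

The right-hand side of \eqref{eq:PCF1} at $\hat\om$ is
$$
\Big(1+\frac{\nu^2b}{2a}\Big)\om_\HH
-\frac{\nu b}{4a}\,i(e\wedge\bar\phi_p+\phi_p\wedge\bar e).
$$
The flow therefore reduces to
$$
\dot a=1+\frac{\nu^2b}{2a},\qquad \dot b=0,\qquad \dot p=\frac{\nu}{4a},
$$
and so $a=t+O(\log t)$ and $p=O(\log t)$. The unitary coframe
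$(\sqrt a\,e,\sqrt b\,\phi_p)$ has constant structure functions of size
$O(t^{-1/2})$, so the solution is of Type III. We have
$\hat\om/t\ge\om_\HH$ and $\hat\om/t-\om_\HH=O(t^{-1}\log^2t)$, and (4)
holds with $\Phi_\lambda(z)=\sqrt{\lambda/b}\,z$. Thus $\hat\om(t)$ is a
model solution. The result follows from Lemma \ref{lem:immortal} and
Proposition \ref{prop:reduction}.
\end{proof}

\subsection{Oeljeklaus--Toma manifolds}

The cohomology of these manifolds is studied in \cite{ADOS}. We give a
direct proof of the statement that we need.

\begin{lemma}\label{lem:OTclass}
The Aeppli class of any pluriclosed metric $\om$ on an Oeljeklaus--Toma
manifold contains a form
\begin{equation}\label{eq:OTmodel}
\hat\om=i\sum_{l,k}A_{lk}\,e_l\wedge\bar e_k
+i\sum_jb_j\,y_j\,dz_j\wedge d\bar z_j,
\end{equation}
where $A$ is a constant hermitian matrix and the $b_j$ are positive
constants. The diagonal entries of $A$ can be chosen arbitrarily.
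\end{lemma}

\begin{proof}
We first expand $\om=\sum_\mu\om_\mu$ in a Fourier series along the torus
$(\RR^q\times\CC^q)/\Lambda$. The index $\mu$ runs over the lattice in $K$
dual to $\Lambda$ under the trace form, and the corresponding character is
$$
\exp2\pi i\sum_j\big(\sigma_j(\mu)\Re w_j+2\Re(\sigma_{q+j}(\mu)z_j)\big).
$$
Each $\om_\mu$ is $\partial\dbar$-closed, and $u^*\om_\mu=\om_{u\mu}$ for
$u\in U$.

Fix $\mu\ne0$, so that none of its conjugates vanishes. In the coframe
$(e_j,\sqrt{y_j}\,dz_j)$ the coefficients of $\om$ are bounded, together
with all their derivatives along the dual frame. Integrating by parts
repeatedly with the vector fields $y_j\,\partial/\partial\Re w_j$ and
$y_j^{-1/2}\partial/\partial z_j$, we see that $\om_\mu$ and its derivatives
decay faster than any power of $\max_j\max\{y_j,y_j^{-1}\}$. For
$Z=\partial/\partial z_1$ we have
$$
\mathcal L_{\bar Z}\mathcal L_Z\om_\mu=-4\pi^2|\sigma_{q+1}(\mu)|^2\om_\mu .
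$$
Lemma \ref{lem:cartan} then gives $\om_\mu=\partial\beta+\dbar\beta'$, with
$\Lambda$-invariant forms $\beta$ and $\beta'$ that decay in the same way.
The sums of their translates by $U$ converge to smooth forms on $X$. As $U$
acts freely on $K\setminus\{0\}$, the sum of the Fourier terms over the
orbit of $\mu$ is Aeppli-exact on $X$. Aeppli-exact forms make up a closed
space, so we may replace $\om$ by the term $\mu=0$, whose coefficients
depend only on $y$.

Next we expand along the base. Let $\Theta$ be one of the monomials $1$,
$dz_j$, $d\bar z_j$, $dz_j\wedge d\bar z_k$. The exponents
$\theta\in\CC^q$ for which $y^\theta\Theta$ is $U$-invariant form a coset of
$2\pi i(\log U)^*$. By \eqref{eq:units}, $\Re\theta_l$ is half the number of
times that the index $l$ occurs in $\Theta$. Fourier expansion on
$\RR^q/\log U$ writes $\om$ as a convergent sum of elements of the
finite-dimensional double complexes
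$$
\mathcal C_{\theta,\Theta}
=\operatorname{span}\{y^\theta e_I\wedge\bar e_J\wedge\Theta\}.
$$
Each of these elements is $\partial\dbar$-closed.

Suppose that $\theta_l\notin\{0,1\}$ for some $l$. Then
$\partial y_l^{\theta_l}$, $\dbar y_l^{\theta_l}$ and
$\partial\dbar y_l^{\theta_l}$ are non-zero multiples of
$y_l^{\theta_l}e_l$, $y_l^{\theta_l}\bar e_l$ and
$y_l^{\theta_l}e_l\wedge\bar e_l$. So every element of
$\mathcal C_{\theta,\Theta}$ can be written uniquely as
$$
\eta_0+\partial\eta_1+\dbar\eta_2+\partial\dbar\eta_3,
$$
where the $\eta_i\in\mathcal C_{\theta,\Theta}$ contain neither $e_l$ nor
$\bar e_l$. If the element is $\partial\dbar$-closed then $\eta_0=0$, and
the element is Aeppli-exact.

The only terms left have $\Theta=1$ and $\theta=0$, or
$\Theta=dz_j\wedge d\bar z_j$ and $y^\theta=y_j$. Their sum has the form
\eqref{eq:OTmodel}. Each $b_j$ is an average of a positive coefficient of
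$\om$, so it is positive. The last claim follows from
$ie_l\wedge\bar e_l=D(ie_l)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} for Oeljeklaus--Toma manifolds]
Let $N$ be the off-diagonal part of the matrix $A$ in \eqref{eq:OTmodel},
and suppose that $A>0$. Then $\det\hat g$ is a constant multiple of
$\prod y_l^{-1}$. From
$\partial(e_l\wedge\bar e_k)=\frac1{2i}e_l\wedge e_k\wedge\bar e_k$ and
$\partial\log y_l=\frac1{2i}e_l$ we obtain
$$
\tau=\frac1{2i}\sum_l(1+\epsilon_l)\,e_l,\qquad
|\epsilon_l|\le C\,|A^{-1}|\,|N|,
$$
where the $\epsilon_l$ are smooth functions of $A$ alone. Hence
\eqref{eq:PCF1} reduces to
$$
\dot A_{ll}=\tfrac34+\tfrac12\Re\epsilon_l,\qquad \dot N=0,\qquad\dot b_j=0 .
$$
Choose $a$ so large that $A>0$ and $|\epsilon_l|\le\frac12$ whenever all
diagonal entries are at least $a$, and start at $A_{ll}=a$. Then
$\frac12\le\dot A_{ll}\le1$ for all time. It follows that
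$\epsilon_l=O(1/t)$, and so
$$
A=\tfrac34t\operatorname{Id}+O(\log t).
$$
In the coframe $(\sqrt t\,e_l,\sqrt{b_jy_j}\,dz_j)$ the metric has constant
coefficients, which tend to the identity matrix. The structure functions are
constant and of size $O(t^{-1/2})$. So the solution is of Type III.
Conclusion (4) holds with $\Phi_\lambda(z)_j=\sqrt{\lambda/b_j}\,z_j$, and
the other properties of a model solution follow from the formula for $A$. We
conclude by Lemma \ref{lem:immortal} and Proposition \ref{prop:reduction}.
\end{proof}

\section{K\"ahler and Bismut Hermitian--Einstein backgrounds}
\label{sec:further}

In this last section the curvature need not decay. Proposition
\ref{prop:contraction} still gives information, in two different ways.

\subsection{K\"ahler manifolds with nef canonical bundle}

We use two results of Streets \cite[Th.~1.1 and Lemma~2.1]{S26}. On a
compact K\"ahler manifold, the Aeppli class of any pluriclosed metric
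contains a K\"ahler metric. Furthermore, the flow exists for as long as the
evolving class contains a metric. When $K_X$ is nef, every class is
therefore immortal.

\begin{proof}[Proof of Theorem \ref{th:kahler}]
The statement about Type III is Corollary \ref{cor:III}. Join $\hat\om(0)$
to $\om(0)$ by a segment. Proposition \ref{prop:contraction} gives
$$
\om(t)-\hat\om(t)=D\beta(t),\qquad \beta(t)=\int_0^1\alpha_s(t)\,ds .
$$
Fix a K\"ahler metric $\chi$. Then
$|\alpha_s|^2_\chi\le L^2\tr_\chi\om_s$. By \eqref{eq:PCF1}, the integral
$\int_X\om_s\wedge\chi^{n-1}$ is independent of $s$ and affine in $t$.
Therefore $\|\beta(t)\|_{L^2(\chi)}\le C\sqrt{1+t}$, and $D\beta(t)/t\to0$
as currents. The last claim follows because $\hat\om(t)/t$ has the stated
limit, by Song and Tian \cite{SoT}.
\end{proof}

\subsection{Convergence and uniqueness}

Here we use the defect in \eqref{eq:bochner}. It forces the inner symmetry
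to act trivially in the limit, and Lemma \ref{lem:inner} then produces
holomorphic vector fields.

\begin{proof}[Proof of Theorem \ref{th:BHE}]
By \eqref{eq:PCF1}, the Aeppli class of $\rho_B^{1,1}$ does not depend on
the metric. As $\rho_B(\om_*)=0$, the flow preserves Aeppli classes.

Join $\om_0\equiv\om_*$ to the given solution $\om_1$ as in Proposition
\ref{prop:contraction}. Call $s$ \emph{good} if $\om_s(t)$ converges
smoothly to a point of the $\Aut_0(X)$-orbit of $\om_*$. Clearly $0$ is
good. Fix $r>0$ with $\kappa(\om_*)\le(2r)^{-2}$. We show that if $s_0$ is
good, then so is every point of
$$
I=[s_0,\,s_0+r/(2cL)]\cap[0,1].
$$
The theorem follows after finitely many steps.

Since $s_0$ is good, $\ell_{s_0}(t)\ge r$ for large $t$. We apply Theorem
\ref{th:comparison} to the subsegments of $I$ that begin at $s_0$. For
$s\in I$ and large $t$, it shows that $\ell_s(t)\ge r/2$ and that the
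metrics $g_s(t)$ stay in a $C^\infty$-compact set of metrics. By Lemma
\ref{lem:bernstein}, the forms $\alpha_s(t)$ are uniformly bounded in
$C^\infty$.

Fix $s\in I$. The function $\max_X|\alpha_s(t)|^2$ is non-increasing, so it
has a limit. For any $t_k\to\infty$, a subsequence of
$(g_s,\alpha_s)(t_k+\cdot)$ converges to an eternal solution of
\eqref{eq:PCF} and \eqref{eq:linear} on which $\max_X|\alpha|^2$ is
constant. By the strong maximum principle and \eqref{eq:bochner}, this limit
has $\bP\alpha=0$. Therefore $\bP\alpha_s(t)\to0$ smoothly as $t\to\infty$.

Let $Y_s(t)$ be the vector field of Lemma \ref{lem:inner}. For fixed $t$,
define an isotopy by
$$
\partial_s\varphi_{s,t}=-\tfrac12Y_s(t)\circ\varphi_{s,t},\qquad
\varphi_{s_0,t}=\operatorname{Id}.
$$
By Lemma \ref{lem:inner}, the $s$-derivatives of $\varphi_{s,t}^*g_s(t)$ and
$\varphi_{s,t}^*J$ are uniformly bounded in $C^\infty$, and tend to zero for
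each $s$. By dominated convergence,
$$
\varphi_{s,t}^*g_s(t)-g_{s_0}(t)\to0,\qquad \varphi_{s,t}^*J\to J .
$$
The vector fields $Y_s(t)$ are bounded in $C^\infty$. Hence, along a
sequence $t_k\to\infty$, the isotopies converge to a continuous path of
biholomorphisms starting at the identity. It follows that
$\om_s(t_k)\to\psi^*\om_*$ for some $\psi\in\Aut_0(X)$.

Finally, $D$ has closed range, so by the open mapping theorem
$\om_s(t_k)-\psi^*\om_*=D\beta_k$ with $\beta_k\to0$. We apply Theorem
\ref{th:comparison} to the static solution $\psi^*\om_*$ and the solution
starting at $\om_s(t_k)$. It gives
$$
\sup_{t\ge t_k+1}\|\om_s(t)-\psi^*\om_*\|_{C^m}\longrightarrow0
\qquad\text{as }k\to\infty,
$$
for every $m$. Thus $s$ is good.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADT} D. Angella, G. Dloussky and A. Tomassini, \emph{On Bott--Chern
cohomology of compact complex surfaces}, Ann. Mat. Pura Appl. \textbf{195}
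(2016).

\bibitem{ADOS} D. Angella, A. Dubickas, A. Otiman and J. Stelzig, \emph{On
metric and cohomological properties of Oeljeklaus--Toma manifolds}, Publ.
Mat. \textbf{68} (2024).

\bibitem{AFSU} V. Apostolov, X. Fu, J. Streets and Y. Ustinovskiy, \emph{The
generalized K\"ahler Calabi--Yau problem}, preprint (2022).

\bibitem{Bol} J. Boling, \emph{Homogeneous solutions of pluriclosed flow on
closed complex surfaces}, J. Geom. Anal. \textbf{26} (2016).

\bibitem{FSV} E. Fusi, J. Stanfield and L. Vezzoni, \emph{Long-time
existence of the pluriclosed flow on some fibrations}, arXiv:2606.23540.

\bibitem{FV} E. Fusi and L. Vezzoni, \emph{On the pluriclosed flow on
Oeljeklaus--Toma manifolds}, Canad. J. Math. \textbf{76} (2024).

\bibitem{GJS} M. Garcia-Fernandez, J. Jordan and J. Streets,
\emph{Non-K\"ahler Calabi--Yau geometry and pluriclosed flow}, J. Math.
Pures Appl. \textbf{177} (2023), arXiv:2106.13716.

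\bibitem{GRT} M. Garcia-Fernandez, R. Rubio and C. Tipler,
\emph{Infinitesimal moduli for the Strominger system and Killing spinors in
generalized geometry}, Math. Ann. \textbf{369} (2017).

\bibitem{Inoue} M. Inoue, \emph{On surfaces of class $VII_0$}, Invent. Math.
\textbf{24} (1974).

\bibitem{JS} J. Jordan and J. Streets, \emph{On a Calabi-type estimate for
pluriclosed flow}, Adv. Math. \textbf{366} (2020), arXiv:1909.00808.

\bibitem{Lee} K.-H. Lee, \emph{Dynamical stability of pluriclosed and
generalized Ricci solitons}, arXiv:2504.12525.

\bibitem{OT} K. Oeljeklaus and M. Toma, \emph{Non-K\"ahler compact complex
manifolds associated to number fields}, Ann. Inst. Fourier \textbf{55}
(2005).

\bibitem{Oti} A. Otiman, \emph{Special Hermitian metrics on Oeljeklaus--Toma
manifolds}, Bull. Lond. Math. Soc. \textbf{54} (2022).

\bibitem{SoT} J. Song and G. Tian, \emph{Canonical measures and
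K\"ahler--Ricci flow}, J. Amer. Math. Soc. \textbf{25} (2012).

\bibitem{SBI} J. Streets, \emph{Pluriclosed flow, Born--Infeld geometry, and
rigidity results for generalized K\"ahler manifolds}, Comm. Partial
Differential Equations \textbf{41} (2016).

\bibitem{Sgeom} \bysame, \emph{Pluriclosed flow and the geometrization of
complex surfaces}, in Geometric Analysis, Progr. Math. \textbf{333},
Birkh\"auser (2020).

\bibitem{SRYM} \bysame, \emph{Ricci--Yang--Mills flow on surfaces and
pluriclosed flow on elliptic fibrations}, Adv. Math. \textbf{394} (2022).

\bibitem{S26} \bysame, \emph{Pluriclosed flow on K\"ahler manifolds},
arXiv:2611.11614.

\bibitem{ST1} J. Streets and G. Tian, \emph{A parabolic flow of pluriclosed
metrics}, Int. Math. Res. Not. (2010), no.~16.

\bibitem{ST2} \bysame, \emph{Hermitian curvature flow}, J. Eur. Math. Soc.
\textbf{13} (2011).

\bibitem{ST3} \bysame, \emph{Regularity results for pluriclosed flow}, Geom.
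Topol. \textbf{17} (2013).

\bibitem{SW} J. Streets and X. Wang, \emph{Pluriclosed flow on
Oeljeklaus--Toma manifolds}, preprint (2025).

\bibitem{TW} V. Tosatti and B. Weinkove, \emph{The Chern--Ricci flow on
complex surfaces}, Compos. Math. \textbf{149} (2013).

\bibitem{TWY} V. Tosatti, B. Weinkove and X. Yang, \emph{Collapsing of the
Chern--Ricci flow on elliptic surfaces}, Math. Ann. \textbf{362} (2015).

\end{thebibliography}

\end{document}
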